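\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\ep}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\TL}{\mathbb T_L}
\newcommand{\ee}{\mathfrak e}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dv}{\operatorname{div}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\begin{document}

\title[Nearly parallel filaments and the Biot--Savart law]{Nearly parallel Gross--Pitaevskii vortex filaments follow the Biot--Savart law down to the core scale}
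\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Jerrard and Smets derived the Klein--Majda--Damodaran system for nearly parallel vortex filaments from the Gross--Pitaevskii equation, without a rate and on bounded intervals of rescaled time. We prove a stability estimate, for all well-prepared data and filaments of either orientation, around Rosenhead's regularized Biot--Savart law with an explicit core parameter. The error of this law is $O(\ep^\alpha)$ for every $\alpha<1$, where $\ep$ is the core size, and this range of exponents is optimal. The law remains valid on time intervals longer by a factor $|\log\ep|$. We deduce the exact rate of convergence to the Klein--Majda--Damodaran system and its first two corrections.
\end{abstract}

\maketitle

\section{Introduction}

In the physics of superfluids, a quantized vortex is usually modelled as a curve carried by its Biot--Savart velocity, with the singular integral regularized at a length comparable to the core size $\ep$, see \cite{Ro,Sc}. Simpler laws, such as the binormal flow or the system of Klein, Majda and Damodaran \cite{KMD}, keep only the leading order of this model in $1/|\log\ep|$. For $n$ nearly parallel filaments with degrees $d_j=\pm1$, that system reads
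\begin{equation}\label{KMD}
\partial_tf_j=B_0(f)_j:=-i\Big(d_j\partial_{zz}f_j+2\sum_{k\ne j}d_k\frac{f_j-f_k}{|f_j-f_k|^2}\Big),\qquad j=1,\dots,n .
\end{equation}

Let $\omega\subset\R^2$ be a smooth, bounded, simply connected domain containing $0$. Let $\TL=\R/L\Z$ and $\Omega=\omega\times\TL$, with points $(x,z)$, and set
\[
\La=|\log\ep|,\qquad h=\La^{-1/2},\qquad \eta=h^2\log(1/h).
\]
We study the Gross--Pitaevskii equation
\begin{equation}\label{GP}
i\La\,\partial_tu-\Delta u+\ep^{-2}(|u|^2-1)u=0\ \text{ in }\Omega,\qquad \partial_\nu u=0\ \text{ on }\partial\Omega .
\end{equation}
Time is already rescaled here: our $u(t)$ is the function $u_\ep(h_\ep^2t)$ of \cite{JS}. The energy is $E_\ep(u)=\int_\Omega e_\ep(u)$, with $e_\ep(u)=\frac12|\nabla u|^2+\frac1{4\ep^2}(1-|u|^2)^2$. By a solution we mean a weak solution, weakly continuous in $H^1$, such that $E_\ep(u(t))\le E_\ep(u(0))$.

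Building on \cite{CJ}, Jerrard and Smets \cite{JS} treated the case where all $d_j=1$. They proved that the vorticity of a well-prepared solution stays within $o(h)$ of the curves $z\mapsto(hf_j(z,t),z)$, where $f$ solves \eqref{KMD}, on bounded time intervals without collisions. Our goal is to locate the filaments up to the size of their cores, and to follow them for times of order $\La$.

\subsection{Statement of main results}

Let $f:\TL\to\C^n$ be smooth, with $\rho_f:=\min_{z,\,j\ne k}|f_j-f_k|>0$. Let $\Gamma_f$ be the union of the curves $z\mapsto(hf_j(z),z)$, oriented upwards if $d_j=1$ and downwards otherwise, and let $\tau$ be its unit tangent. For $\rho\ge0$ put
\begin{gather*}
Y_f^\rho(X)=\frac12\int_{\Gamma_f}K_\rho(X-X')\,\tau(X')\,ds',\\
K_\rho(X)=\sum_{l\in\Z}\Big(\frac1{\sqrt{|X-lLe_z|^2+\rho^2}}-\frac1{\sqrt{1+l^2L^2}}\Big).
\end{gather*}
The Biot--Savart field of $\Gamma_f$ in $\Omega$ is $j_f^*=\curl Y_f^0+\nabla\beta_f$, where the harmonic function $\beta_f$ makes $j^*_f$ tangent to $\partial\Omega$.

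Let $U(y)=F(|y|)e^{i\theta}$ be the radial degree one solution of $\Delta U+(1-|U|^2)U=0$ in $\R^2$. The number $\gamma=\lim_{\varrho\to\infty}(\int_{|y|<\varrho}e_1(U)-\pi\log\varrho)$ is the constant of \cite{BBH}, see \cite{Mi}. Define
\[
a=\ep\,e^{-\gamma/\pi},\qquad b_f=\curl Y_f^{a}+\nabla\beta_f .
\]
The \emph{Biot--Savart law} moves each point of $\Gamma_f$ with velocity $-2h^2b_f$. In terms of the horizontal and vertical parts of $b_f$, it reads
\begin{equation}\label{BS}
\partial_tf_j=B_\ep(f)_j:=-2h\,\big(b_f^x-h\,b_f^z\,\partial_zf_j\big)(hf_j,z).
\end{equation}
It is Hamiltonian. With $d=\operatorname{diag}(d_j)$ and the $L^2(\TL)$ gradient,
\begin{equation}\label{Ham}
B_\ep=\frac{id}\pi\nabla H_\ep,\qquad H_\ep(f)=\pi\int_{\Gamma_f}Y_f^a\cdot\tau\,ds+\frac12\int_{\partial\Omega}(Y_f^0\times j_f^*)\cdot\nu .
\end{equation}

We call a family $g=g_\ep:\TL\times[0,T_\ep]\to\C^n$ a \emph{regular Biot--Savart motion} if the following hold uniformly in $t$ and $\ep$: $\rho_{g(t)}$ is bounded away from zero; $g$, $\partial_tg$ and $\partial_t^2g$ are bounded in every $H^k$; and
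\[
\|\partial_t^l(\partial_tg-B_\ep(g))\|_{H^3}\le\ep^2,\qquad l=0,1 .
\]
The times $T_\ep$ are arbitrary.

Write $ju=iu\cdot\nabla u$, with the real inner product of $\C$, and $Ju=\frac12\curl ju$. Let $J_xu$ be the vertical component of $Ju$, and set
\[
\cM(u,f;\varphi)=\int_\Omega\varphi\,J_xu-\pi\sum_jd_j\int_0^L\varphi(hf_j(z),z)\,dz .
\]
Let $\dist_1(u,f)$ be the supremum of $\cM(u,f;\varphi)$ over all $\varphi$ vanishing on $\partial\Omega$ with $|\varphi|,|\nabla_x\varphi|\le h^{-1}$. Thus
\[
\dist_1(u,f)=\frac1h\int_0^L\Big\|J_xu(\cdot,z)-\pi\sum_jd_j\delta_{hf_j(z)}\Big\|_{W^{-1,1}(\omega)}dz ,
\]
and the conclusion of \cite{JS} is that $\dist_1(u(t),f(t))\to0$. Let $\dist_2\le\dist_1$ be the same supremum under the additional constraint $|\nabla_x^2\varphi|\le h^{-2}$.

\begin{theorem}\label{T1}
Let $0<\alpha<1$ and let $g$ be a regular Biot--Savart motion. Let $u=u_\ep$ solve \eqref{GP}, with initial data $u^0$ such that
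\begin{equation}\label{h1}
\delta_\ep:=\dist_2(u^0,g(0))+\big(E_\ep(u^0)-H_\ep(g(0))\big)_+\to0
\end{equation}
and
\begin{equation}\label{h2}
\int_{\{\dist(\cdot,\Gamma_{g(0)})>\vartheta h\}}e_\ep(u^0)=o(\La^{1/2})\qquad\text{for every }\vartheta>0 .
\end{equation}
There is a constant $C$, depending only on $\alpha$, $\Omega$, $n$ and the bounds on $g$, with the following property. For small $\ep$ and all $t\in[0,T_\ep]$ such that $Ce^{Ct}(\delta_\ep+\ep^{2\alpha})\le1$,
\begin{equation}\label{c1}
\dist_1(u(t),g(t))^2\le Ce^{Ct}(\delta_\ep+\ep^{2\alpha}).
\end{equation}
For the same $t$, every $\varphi\in C_c^\infty(\R^2\times\TL)$ and $\varphi_h(x,z)=\varphi(x/h,z)$,
\begin{equation}\label{c2}
|\cM(u(t),g(t);\varphi_h)|\le C_\varphi\,e^{Ct}(\delta_\ep+\ep^{2\alpha}).
\end{equation}
\end{theorem}

The second theorem provides regular motions near every smooth solution of \eqref{KMD}. Let $\beta^0$ be the harmonic function in $\omega$ for which $x^\perp/|x|^2+\nabla\beta^0$ is tangent to $\partial\omega$, and set
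\[
c_\omega=-2\Big(\sum_kd_k\Big)\nabla\beta^0(0),\qquad B_1(f)_j=-i\sum_{k\ne j}d_k\,\partial_{zz}f_k .
\]

\begin{theorem}\label{T2}
Let $f$ be a smooth solution of \eqref{KMD} on $[0,T]$ with $\rho_{f(t)}>0$. Let $f^1$ solve $\partial_tf^1=B_0'(f)f^1+B_1(f)$ with $f^1(0)=0$. There is a regular Biot--Savart motion $g$ on $[0,T]$ such that, in every $H^k$,
\[
g(0)=f(0)+O(\ep^2),\qquad g_j=f_j+h\,t\,c_\omega+\eta f^1_j+O(h^2).
\]
\end{theorem}

\begin{corollary}\label{C1}
Let $f,g$ be as in Theorem \ref{T2} and $u$ as in Theorem \ref{T1}. On $[0,T]$,
\[
\dist_1\big(u(t),f+htc_\omega+\eta f^1\big)\le C(\delta_\ep^{1/2}+h^2).
\]
Moreover $\sup_{[0,T]}\dist_1(u(t),f(t))$ is bounded above and below by positive multiples of
\begin{itemize}
\item[$i)$] $|\log\ep|^{-1/2}$, if $c_\omega\ne0$ and $\delta_\ep=O(h^2)$;
\item[$ii)$] $\log|\log\ep|/|\log\ep|$, if $c_\omega=0$, $n\ge2$, $\partial_zf(0)\not\equiv0$ and $\delta_\ep=O(\eta^2)$.
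\end{itemize}
\end{corollary}

\noindent{\bf Comments.}
For smooth $f$, the hypotheses of the main theorem of \cite{JS} imply \eqref{h1} and \eqref{h2}. Indeed, \eqref{h2} follows from Propositions 1 and 3 there. The lower bound in that Proposition 1, applied to the state $U_{f(0)}$ defined below, gives \eqref{h1}. When both signs occur, \eqref{h2} rules out data in which two opposite filaments have been cut and reconnected over a short range of heights.

The circulations of $j_f^*$ lie in $2\pi\Z$, because the vertical one is constant away from the filaments and, for $\curl Y^0_f$, vanishes at infinity. Hence $j_f^*=ju_f^*$ for a map $u_f^*$ of modulus one. The state
\[
U_f=F\big(\dist(\cdot,\Gamma_f)/\ep\big)\,u_f^*
\]
satisfies \eqref{h2}, and $u^0=U_{g(0)}$ has $\delta_\ep\le\ep^2\La^C$ by Lemma \ref{L2}. For this datum and $t=o(\La)$ we get $\dist_1\le\ep^{1-o(1)}$, and the error in \eqref{c2} is $\ep^{2-o(1)}$. Neither exponent can be increased, even at $t=0$, since the vorticity is spread over a core of size $\ep$. The errors remain positive powers of $\ep$ up to $t=c\La$, which is a time of order one before rescaling.

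On such intervals \eqref{KMD} is no longer valid. Let $\omega$ be a disc centred at $0$, let $n\ge2$ and all $d_j=1$, and let $0\ne k\in\frac{2\pi}L\Z$. By screw and rotation symmetry, \eqref{BS} has the global solution $g_j=\varrho\,e^{i(kz+2\pi j/n+\varOmega_\ep t)}$. Lemma \ref{L8} gives $\varOmega_\ep=k^2-(n-1)\varrho^{-2}-\eta k^2+O(h^2)$. The solution of \eqref{GP} issued from $U_{g(0)}$ follows these helices until $t=c\La$. It therefore leaves the corresponding solution of \eqref{KMD} at times of exact order $\La/\log\La$.

The core constant in the speed of a vortex ring goes back to Roberts and Grant \cite{RG}. Bustamante and Nazarenko \cite{BN} obtained a cut-off Biot--Savart law by evaluating the Hamiltonian on filament configurations. In the plane, Jerrard and Spirn \cite{JSp2} proved the point vortex law with an error that is a power of $\ep$, on logarithmic time scales. In three dimensions, the closest result is that of del Pino, Juneman, Musso and Wei \cite{DJMW}. For one closed filament and bounded rescaled times, they construct particular solutions whose zero set is within $\ep\La^C$ of a curve moving by a finite-part Biot--Savart law. They point out that general data and long times are open. Theorem \ref{T1} treats all well-prepared data, interacting filaments and times longer by a factor $\La$, but only in the nearly parallel geometry. We do not treat collisions, and we ask for more smoothness of the curves than \cite{JS} does.

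The proof is a modulated energy argument based on the momentum identity, in the line of \cite{J,JS2,Se}. The main obstacle is vortex stretching. It produces a term that is linear in the deformation of the core, and estimating this term at each fixed time would limit the precision to $1/\La$. We show in Proposition \ref{P4} that it is quadratic after integration in time. This relies on the coercivity theorem of Gravejat, Pacherie and Smets \cite{GPS}.

The rest of this introduction states the intermediate results and deduces Theorem \ref{T1}. Those involving time are proved in Section \ref{S2}, the variational ones in Section \ref{S3}, and those concerning only the curves, including Theorem \ref{T2}, in Section \ref{S4}.

\subsection{Further notation}

We fix $\alpha$ and $g=g(t)$, and drop the index $g$ from $\Gamma,j^*,u^*,b$. Positive constants $C,c$ may change from line to line. They depend on only finitely many derivatives of the curves.

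Let $\cT_\rho$ be the $\rho$-neighbourhood of $\Gamma$. Fix $r=r_0h$, with $r_0$ so small that the $n$ tubes forming $\cT_{3r}$ are disjoint, and put $\cT=\cT_r$. We use arclength $s$ and normal coordinates $y$, taken locally in a parallel normal frame. The metric is $dy^2+m^2ds^2$ with $m=1-\kappa\cdot y$. The curvature vector $\kappa$ and its derivatives are $O(h)$. A \emph{slice} is a disc $D=\{|y|<r\}$ at fixed $s$. When time varies, we label a slice by the height of its centre instead, which multiplies $m$ by a smooth factor $1+O(h^2)$. Write $y^\perp=\tau\times y$ and $j_0=\nabla\theta=y^\perp/|y|^2$. For a normal vector $\ell$ let
\[
p_\ell=\tfrac12(\ell\cdot y)\log\tfrac{|y|}r,\qquad q_\ell=\tfrac12(\ell\cdot y^\perp)\big(\log\tfrac{|y|}r-1\big),
\]
so that
\begin{equation}\label{pq}
(\ell\cdot y)j_0=\nabla_y^\perp p_\ell+\nabla_yq_\ell .
\end{equation}
A field is \emph{solenoidal} if it is divergence free in $\Omega$ and tangent to $\partial\Omega$. If $p=0$ on $\partial\cT$, then $1_\cT\, m^{-1}\nabla_y^\perp p=-\curl(1_\cT\,p\nabla s)$ is solenoidal.

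\begin{lemma}\label{L1}
We have $|\nabla^kj^*|\le C\dist(\cdot,\Gamma)^{-1-k}$ for $k=0,1$. In $\cT$, $j^*=j_0+\nabla q_\kappa+R$, where $\curl R=0$ and
\[
|R|\le C/h,\qquad|R\cdot\tau|\le C,\qquad\|\nabla R\|_{L^\La(\cT)}\le C\La .
\]
In the coordinates $(y,s)$, each $\partial_s^kR$, and also $\partial_tR$, is bounded in $W^{1,4}$ by a power of $\La$.
\end{lemma}

By Morrey's inequality, a bound $\|\nabla Z\|_{L^\La}\le C\La$ gives, on each slice,
\begin{equation}\label{morrey}
|Z(y)-Z(y')|\le C\La(|y-y'|+\ep^{10}).
\end{equation}
Similarly, the region $|y|<\ep^{10}$ never matters in the integrals below that contain $\log|y|$, so we treat $\log(r/|y|)$ as $O(\La)$.

Set $A=j^*-1_\cT j_0$. In $\cT$ write locally $A=\nabla\phi$ and $u=e^{i\phi}v$. Outside $\cT$ write $u=u^*v$. We use only quantities that are unchanged when $v$ is multiplied by a constant phase. On a slice, $e_\ep(v)$, $jv$ and $Jv$ refer to the variable $y$, and
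\[
E_0=\pi\log\frac r\ep+\gamma=\pi\log\frac ra,\qquad P=\frac1{2\ep^2}\int_D(1-|u|^2)^2dy .
\]
Fix a smooth $\varpi$ with $\varpi(\varrho)=1/\varrho$ for $\varrho\ge1/4$. Let $\tilde\jmath v=\varpi(|v|^2)jv$ and $\tilde Jv=\frac12\curl\tilde\jmath v$. Then $\tilde Jv$ is a bounded multiple of $1_{\{|v|\le1/2\}}Jv$, and $|jv-\tilde\jmath v|\le C|1-|v|^2||\nabla v|$. Let $\chi(y)$ be a radial cut-off equal to $1$ for $|y|\le r/6$ and to $0$ for $|y|\ge r/4$. Finally, for a vector field $V$ let
\[
\cS(u;V)=\int_\Omega\nabla V:\nabla u\otimes\nabla u+\frac{\dv V}{4\ep^2}(|u|^4-1)+\frac14\nabla\dv V\cdot\nabla|u|^2 .
\]

\begin{lemma}\label{L2}
Let $V$ be smooth, compactly supported and solenoidal, with derivatives bounded by powers of $\La$. Up to errors $O(\ep^2\La^C)$,
\begin{gather}
b=R+\frac{E_0}{2\pi}\,\tau\times\kappa\quad\text{on }\Gamma,\label{bR}\\
E_\ep(U_g)=H_\ep(g)=E_0|\Gamma|+\int_\Omega\big(A\cdot j^*-\tfrac12|A|^2\big),\label{EU}\\
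\cS(U_g;V)=-2\pi\int_\Gamma(\tau\times b)\cdot V,\label{SU}
\end{gather}
and $\int V\cdot(jU_g-j^*)$ and $\dist_2(U_g,g)$ vanish.
\end{lemma}

\subsection{Variational estimates}

In this subsection $u\in H^1(\Omega)$ satisfies $E_\ep(u)\le2\pi nL\La$. Put $\mathsf n(s)=\int_D\chi(2y)\,\tau\cdot Ju\,dy$. A slice is \emph{regular} if $\mathsf n\ge\pi/2$ and $\int_De_\ep(v)\le\frac54\pi\La$. Write $U_w=U((y-w)/\ep)$ and $\nabla_w=\nabla_y-i\,jU_w$.

\begin{proposition}\label{P1}
There are $C_1,c_0>0$ such that every regular slice contains a point $w$, with $|w|\le r/8$, for which
\[
\ee_0:=\int_De_\ep(v)-E_0+C_1\frac{|w|^2}{r^2}+2\ep^{2\alpha}\ \ge\ \frac{|w|^2}{r^2}+\ep^{2\alpha}
\]
and the following hold.

$(i)$ We have $P+\int_{\{|v|\le1/2\}}|\nabla_yv|^2\le C(1+\ee_0)$ and
\[
\ep^{-2}\int_D(|v|^2-|U_w|^2)^2+\int_{D\setminus\cB}(|\nabla_wv|-|\nabla_wU_w|)^2\le C\ee_0 ,
\]
where $\cB=\emptyset$ if $\ee_0\le c_0$, and $\cB=\{|y-w|<\ep^c\}$ otherwise.

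$(ii)$ We have $jv-jU_w=\xi_1+\xi_2$, with $\|\xi_1\|_{L^2}^2\le C\ee_0$ and
\[
\|\xi_2\|_{L^1}+\|Jv-JU_w\|_{W^{-1,1}}+\|(j-\tilde\jmath)v-(j-\tilde\jmath)U_w\|_{L^1}\le\ep^c\ee_0 .
\]

$(iii)$ If $\ee_0\le c_0$, the last bound improves to $C\ep\sqrt{\La\ee_0}$. Moreover, up to a constant phase, $v(w+\ep\,\cdot)$ extends to a function $\Psi=U+\psi$ on $\R^2$ such that
\begin{gather}
\int_{\R^2}\frac{|\nabla\psi|^2}{1+|y|}+\frac{|\psi|^2}{1+|y|^3}+(|\Psi|^2-F^2)^2\le C\ee_0,\label{core1}\\
\|\nabla\Psi\otimes\nabla\Psi-\nabla U\otimes\nabla U\|_{L^1+L^2}+\|j\Psi-jU\|_{L^1+L^2}\le C\sqrt{\ee_0}.\label{core2}
\end{gather}
\end{proposition}

We choose $w$ measurably. On the other slices we set $w=0$ and $\ee_0=\La+\int_De_\ep(v)$. The \emph{deficits} of a slice and of $u$ are
\[
\ee=\ee_0+\int_D|\partial_sv|^2dy,\qquad\cD=\int_\Gamma\ee\,ds+\int_{\Omega\setminus\cT}e_\ep(v).
\]
Note that $\La|w|^2\le C\ee$. A quantity is \emph{negligible} if it is $O(\ep^c\ee)$ on a slice, or $O(\ep^c\cD)$ globally. Since $\ee\ge\ep^{2\alpha}$, this includes $\ep^2\La^C$ and $\ep\La^C\sqrt{\ee}$.

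\begin{proposition}\label{P2}
Let $Z$ be solenoidal, with $|Z|\le C/h$ and $|\int_\Omega Z\cdot e_z|\le Ch$. Then
\begin{equation}\label{lin0}
\Big|\int_\Omega Z\cdot(ju-j^*)\Big|\le C(\sqrt\cD+\cD).
\end{equation}
If also $Z_\perp=Z-(Z\cdot\tau)\tau$ satisfies $\|\nabla Z_\perp\|_{L^\La(\cT_{r/4})}\le C\La$, then
\begin{equation}\label{lin1}
\int_\Omega Z\cdot(ju-j^*)=2\pi\int_\Gamma\hat Y_s(w)\,ds+O\big(h(1+\|Z\cdot\tau\|_{L^\infty(\cT)})\cD\big),
\end{equation}
where $\hat Y_s(y)=\int_0^1(mZ)(\varrho y)\cdot(y\times\tau)\,d\varrho=Z(0)\cdot(y\times\tau)+O(\La|y|^2+\ep^2)$.
\end{proposition}

We must also exclude slices that have lost their vortex. Fix a small absolute exponent $\varsigma>0$. We call $u$ \emph{admissible} if the mean of $\mathsf n$ over every arc of $\Gamma$ of length $\ep^\varsigma$ is at least $3\pi/4$, and \emph{strictly admissible} if it is at least $7\pi/8$.

\begin{lemma}\label{L3}
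If $u$ is admissible, the length of $\{\mathsf n<\pi/2\}$ is negligible. There is $c_1>0$ such that $u$ is strictly admissible whenever $\cD\le c_1$. For small $\ep$, the initial data of Theorem \ref{T1} are strictly admissible.
\end{lemma}

The energy will be modulated by the momentum along the following fields.

\begin{lemma}\label{L4}
Let $\zeta:\TL\to\C^n$ have bounded derivatives, let $M\ge0$ be fixed, and put $V_0=(h\zeta_j,0)$ on the $j$-th filament. There is a field $V$, linear in $(\zeta,M)$, which is the curl of a field supported in $\cT_{2r}$ and vanishing on $\Gamma$. It satisfies $|\nabla^kV|\le Ch^{1-k}$, and in $\cT$
\[
V=V_0-(\partial_sV_0\cdot y)\tau-My^\perp+O(h^2|y|).
\]
In $\cT$ the symmetric part of $\nabla V$ is $S=\lambda\,\mathrm{Id}+\tilde S$, where $m\lambda=\lambda_0(s)+\ell(s)\cdot y$. The quantities $h^{-2}\lambda_0$, $h^{-1}\ell$ and $h^{-2}\tilde S$ are bounded with their derivatives in $(y/h,s)$. The normal-normal block of $\tilde S$ is $O(|y|^2)$ and the mixed block is $O(h|y|)$. If $\partial_t\zeta$ has bounded derivatives, the same bounds hold for $\partial_tV$, and for the time derivatives of $\lambda_0,\ell,\tilde S$ in the coordinates $(y,s)$.
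\end{lemma}

For such a field $\int V\cdot j^*=0$. We set $I_{\zeta,M}(u)=\frac\La2\int_\Omega V\cdot ju$.

\begin{proposition}\label{P3}
We have $|I_{\zeta,M}(u)|\le C\dist_2(u,g)+Ch\cD$. There is a constant $M$ such that, for admissible $u$,
\begin{equation}\label{coer}
c\,\cD-C\ep^{2\alpha}\le E_\ep(u)-H_\ep(g)+I_{\partial_tg,M}(u)\le C\cD .
\end{equation}
\end{proposition}

\subsection{Averaging in time}

Now let $u$ solve \eqref{GP} with $E_\ep(u^0)\le2\pi nL\La$, and let $\cD(t)$ be the deficit of $u(t)$ relative to $g(t)$. The planar vortex has $\frac12\int(1-F^2)^2=\pi$, see \cite{BMR}. At a fixed time, Proposition \ref{P1} gives only $|P-\pi|\le C(\sqrt\ee+\ee)$. On average the square root disappears.

\begin{proposition}\label{P4}
If $\sigma(s,t)$ is bounded in $C^1$, then
\[
\Big|\int_0^{t_1}\!\!\int_\Gamma\sigma\,(P-\pi)\,ds\,dt\Big|\le C\La\int_0^{t_1}\cD\,dt+\ep^c\big(\cD(0)+\cD(t_1)\big).
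\]
\end{proposition}

The factor $\La$ is compensated by the stretching rate, since $\lambda_0=O(h^2)$.

\begin{proposition}\label{P5}
Let $\zeta$ and $\partial_t\zeta$ be bounded in $H^k$, for some large $k=k(\alpha)$, and assume $\|\partial_t\zeta-B_\ep'(g)\zeta\|_{L^2}\le\ep^2$. Then
\[
\big|I_{\zeta,M}(u(t_1))-I_{\zeta,M}(u(0))\big|\le C\int_0^{t_1}\cD\,dt+\ep^c\big(\cD(0)+\cD(t_1)\big).
\]
\end{proposition}

Let $\Pi$ be the projection on the Fourier modes of frequency at most $\ep^{-1/4}$.

\begin{lemma}\label{L5}
Let $l\ge1$. Assume only that $g$ is bounded in $H^{2l+3}$, that $\partial_tg$ is bounded in $H^{2l+1}$, and that $\rho_g\ge c$. Solutions $\zeta=\Pi\zeta$ of $\partial_t\zeta=\Pi B_\ep'(g)\zeta$ satisfy $\|\zeta(t)\|_{H^{2l+1}}\le Ce^{C|t-t'|}\|\zeta(t')\|_{H^{2l+1}}$.
\end{lemma}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{T1}]
Lemma \ref{L3} and Proposition \ref{P3} give $\cD(0)\le C(\delta_\ep+\ep^{2\alpha})$. Since $ju(t)$ is weakly continuous in $L^{3/2}$, the least mean of $\mathsf n$ over arcs of length $\ep^\varsigma$ is continuous in $t$. Let $[0,t^*]$ be the maximal interval on which $u(t)$ is admissible.

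We have $E_\ep(u(t))\le E_\ep(u^0)$, and $\frac d{dt}H_\ep(g)=O(\ep^2)$ by \eqref{Ham}. Proposition \ref{P5} applies to $\zeta=\partial_tg$. Together with \eqref{coer}, it yields $\cD(t)\le C\cD(0)+C\int_0^t\cD$ on $[0,t^*]$, so that
\begin{equation}\label{gron}
\cD(t)\le Ce^{Ct}(\delta_\ep+\ep^{2\alpha}).
\end{equation}
While the right-hand side is at most $c_1$, $u(t)$ is strictly admissible. Hence $[0,t^*]$ contains all such times. Now \eqref{c1} follows from \eqref{lin0} with $Z=\frac12\curl(\varphi e_z)$, for which $\int Z\cdot(ju-j^*)=\cM(u,g;\varphi)$.

To prove \eqref{c2} at time $t_1$, let $\zeta$ solve the equation of Lemma \ref{L5} with $\zeta_j(t_1)=-\Pi[\nabla^\perp_x\varphi(g_j(t_1),\cdot)]$. At time $t_1$, the fields $\frac12\curl(\varphi_he_z)$ and $\frac\La2V$ agree on $\Gamma$ up to $O(\ep^2)$. By \eqref{lin1},
\[
\cM(u(t_1),g(t_1);\varphi_h)=I_{\zeta,0}(u(t_1))+O(\cD(t_1)).
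\]
Lemma \ref{L5}, with $l$ large, shows that $\zeta/(C_\varphi e^{Ct_1})$ satisfies the hypotheses of Proposition \ref{P5} on $[0,t_1]$. We conclude by \eqref{gron} and the first assertion of Proposition \ref{P3} at $t=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
The upper bounds follow from \eqref{c1} and Theorem \ref{T2}. The lower bounds follow from \eqref{c2}, with $\varphi$ affine in $x$ near each filament. In case $ii)$ we have $\partial_tf^1(0)=B_1(f(0))\ne0$, because for $n\ge2$ the equation $B_1(f)=0$ forces $\partial_{zz}f=0$.
\end{proof}

\section{Dynamics}\label{S2}

We use the balance laws for mass and momentum,
\begin{equation}\label{laws}
\La\,\partial_t|u|^2=2\dv ju,\qquad\frac\La2\frac d{dt}\int V\cdot ju=\frac\La2\int\partial_tV\cdot ju-\cS(u;V).
\end{equation}
The first holds with zero flux through $\partial\Omega$, and the second for compactly supported $V$. Both are valid for weak solutions, by mollification, since the cubic term lies in $L^2$.

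\begin{proof}[Proof of Lemma \ref{L4}]
Let $V^1=V_0-(\partial_sV_0\cdot y)\tau-My^\perp$. Using $\partial_sy=-(\kappa\cdot y)\tau$, one finds that the normal-normal block of its strain vanishes and the mixed block is $O(h^2|y|)$. Also $-m\dv V^1=\sigma_0+\sigma_1\cdot y$, with $\sigma_0=-\tau\cdot\partial_sV_0=O(h^2)$ and $\sigma_1=O(h)$. Put $\ell'=\sigma_1+\frac32\sigma_0\kappa$ and
\[
W=\tfrac12\sigma_0y+\tfrac12(\ell'\cdot y)y-\tfrac14|y|^2\ell' .
\]
The symmetric part of $\nabla_yW$ is $\frac12(\sigma_0+\ell'\cdot y)\mathrm{Id}$. Moreover $\dv_y(mW)=\sigma_0+\sigma_1\cdot y+Q(y)$, where $Q$ is a quadratic form of size $O(h^2)$. Hence $V^1+W-Q(y)y/(4m)$ is divergence free in $\cT_{2r}$. It has the stated form, with $\lambda_0=\sigma_0/2$ and $\ell=\ell'/2-\lambda_0\kappa$. Formula \eqref{homot} below gives it a potential vanishing on $\Gamma$, which we cut off between $\cT$ and $\cT_{2r}$. The bounds on time derivatives hold because the tubes move at speed $O(h)$.
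\end{proof}

\subsection{Proof of Proposition \ref{P5}}

By \eqref{laws}, the derivative of $I_{\zeta,M}(u(t))$ is
\[
\cG(u)=\frac\La2\int\partial_tV\cdot ju-\int S:\nabla u\otimes\nabla u .
\]

{\bf 1.} We first show that at each time there are a number $k_0$, a normal field $k_1$ on $\Gamma$ and a function $\Theta$, all independent of $u$ and $\alpha$, such that
\begin{equation}\label{expG}
\cG(u)=k_0+\int_\Gamma k_1\cdot w-\int_\Omega\nabla\Theta\cdot ju+\int_\Gamma\lambda_0(P-\pi)+O(\cD).
\end{equation}
Proposition \ref{P2} applies directly to $\frac\La2\partial_tV$. For the other term, extend $\lambda$ by $0$ and $\tilde S$ by $S$ outside $\cT$. With $\nabla^*=\nabla-ij^*$,
\[
\nabla u\otimes\nabla u=\nabla^*u\otimes\nabla^*u+j^*\otimes ju+ju\otimes j^*-|u|^2j^*\otimes j^* .
\]
The vanishing of $\tilde S$ on $\Gamma$ and estimates \eqref{s1}, \eqref{negl} below give
\[
\int\tilde S:\nabla u\otimes\nabla u=\text{const}+2\int\tilde Sj^*\cdot(ju-j^*)+O(\cD).
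\]
In $\int\lambda|\nabla u|^2$ we use $|\nabla u|^2=|\nabla v|^2+2A\cdot ju-|A|^2|u|^2$, the identity $\int_D|\nabla_yv|^2=2E_0-P+O(\ee)$, and \eqref{s2}. Altogether,
\begin{multline*}
\int S:\nabla u\otimes\nabla u=\text{const}+(2E_0-\pi)\int_\Gamma\ell\cdot w-\int_\Gamma\lambda_0(P-\pi)\\
+\int Z\cdot(ju-j^*)+O(\cD),
\end{multline*}
where, by \eqref{pq},
\[
Z=2\tilde Sj^*+2\cdot1_\cT\Big(\lambda A+\frac{\nabla_yq_\ell}m\Big)=2Sj^*-\frac{2\cdot 1_\cT}m\nabla_y^\perp\Big(\lambda_0\log\frac{|y|}r+p_\ell\Big).
\]
The second expression shows that $\dv Z=2\dv(Sj^*)$ and $\int Z\cdot e_z=O(h)$.

We now remove the gradient part of $Z$. Let $\Theta_0=2\chi(y/3)(\lambda q_\kappa+q_\ell/m)$ and $Z_1=Z-\nabla\Theta_0$. In $\cT_{r/2}$,
\[
\tfrac12Z_1=\tilde Sj^*+\lambda R-q_\kappa\nabla\lambda-q_\ell\nabla(1/m)-m^{-2}\partial_sq_\ell\,\tau .
\]
By Lemmas \ref{L1} and \ref{L4}, every term here has gradient $O(1)$ in $L^\La$, except for the tangential part of $\tilde Sj_0$. That part is bounded together with its $s$-derivative. Thus $|Z_1|\le C/h$, and $\dv Z_1$ is $O(1)$ in $L^\La(\cT_{r/2})$, is $O(h^{-2})$ elsewhere, and is supported in $\cT_{2r}$.

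Solve $\Delta\Theta_1=\dv Z_1$ with Neumann conditions. Green's formula gives $|\nabla\Theta_1|\le C/h$. In $\cT_{r/2}$, $\Theta_1$ is a harmonic function plus the Newtonian potential of $1_{\cT_{r/2}}\dv Z_1$. The Calder\'on--Zygmund constant in $L^p$ is $O(p)$, so $\|\nabla^2\Theta_1\|_{L^\La(\cT_{r/4})}\le C\La$. Proposition \ref{P2} therefore applies to $Z_1-\nabla\Theta_1$. This proves \eqref{expG}, with $\Theta=\Theta_0+\Theta_1$ normalized to have mean zero.

Each $\partial_s^k\dv Z_1$ is bounded in $L^4(\cT_{r/2})$ by a power of $\La$. Differentiating the equation for $\Theta_1$ in $s$ and using interior $W^{2,4}$ estimates, we find that
\begin{equation}\label{k1reg}
\|k_1\|_{H^N(\Gamma)}\le\La^{C_N}\qquad\text{for every }N.
\end{equation}

{\bf 2.} We show that $k_0$ and $k_1$ are small by evaluating \eqref{expG} on the states $U_f$. Put $\Phi(f,t)=\frac\La2\int V\cdot j_f^*$. A displacement $w_0$ of $\Gamma_f$ changes $\Phi$, to first order, by $\pi\La\int_{\Gamma_f}V\cdot(w_0\times\tau)$. By Lemma \ref{L2},
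\[
\cG(U_f)=\dot\Phi(f)+O(\ep^2\La^C),\qquad\dot\Phi:=\partial_t\Phi+\langle\nabla\Phi,B_\ep\rangle .
\]
We have $\Phi(g(t),t)=0$ and $\nabla\Phi(g(t),t)=\pi id\zeta$. Differentiate these two identities in $t$, and use that $\nabla^2H_\ep=-\pi idB_\ep'$ is symmetric. Up to errors $O(\ep^2\La^C)$, this gives
\[
\dot\Phi(g)=0,\qquad\nabla\dot\Phi(g)=\pi id\,(\partial_t\zeta-B_\ep'(g)\zeta)=0 .
\]

Fix $\alpha'\in(\alpha,1)$, and in this paragraph define the deficits with $\alpha'$. Let $w_0$ be a normal field with $\|w_0\|_{C^k}\le\ep^{\alpha'}$, where $k$ is large and fixed. Let $\Gamma_f$ be $\Gamma$ displaced by $w_0$, and take $u=U_f$. It is admissible, because $\|ju-j_f^*\|_{L^1}\le\ep\La^C$. Each of the following quantities is $O(\ep^{2\alpha'}\La^C)$.
\begin{itemize}
\item $\cG(u)$, by the preceding computation and Taylor's formula.
\item $\cD$, by \eqref{coer}, Lemma \ref{L2} and Taylor's formula. Indeed, for $\zeta=\partial_tg$ the gradient of $H_\ep+\Phi$ at $g$ is $O(\ep^2)$.
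\item $P-\pi$, since on a slice $\dist(\cdot,\Gamma_f)=|y-w_0|(1+O(\ep^{2\alpha'}))$.
\item $\|w-w_0\|_{L^1(\Gamma)}$. Where $\ee\le c$, the last formula and Proposition \ref{P1}$(i)$ give $|w-w_0|\le C\ep\sqrt\ee$. Elsewhere $|w-w_0|\le C\ee$.
\item $\int\nabla\Theta\cdot ju=\int(|u|^2-1)\nabla\Theta\cdot j_f^*$. In the coordinates attached to $\Gamma_f$, the field $1_\cT(|u|^2-1)j_0/m$ is solenoidal, while $j_f^*-1_\cT j_0/m$ and $\nabla\Theta$ are $O(\La^C)$.
\end{itemize}
Hence $k_0+\int k_1\cdot w_0=O(\ep^{2\alpha'}\La^C)$ for all such $w_0$. It follows that $|k_0|\le\ep^{2\alpha}$, and that $k_1=O(\ep^{\alpha'}\La^C)$ in the dual of $C^k$. Interpolation with \eqref{k1reg} gives $\|k_1\|_{L^2}\le\ep^\alpha$. For every $u$, the first two terms of \eqref{expG} are therefore $O(\cD)$.

{\bf 3.} It remains to integrate in time. Proposition \ref{P4}, with $\sigma=\La\lambda_0$, handles the term containing $P$. By \eqref{laws},
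\[
\int_0^{t_1}\!\!\int\nabla\Theta\cdot ju=-\frac\La2\Big[\int\Theta(|u|^2-1)\Big]_0^{t_1}+\frac\La2\int_0^{t_1}\!\!\int\partial_t\Theta\,(|u|^2-1).
\]
Transport the Neumann problem $\Delta\Theta=\dv Z$ by diffeomorphisms of $\Omega$ that follow the slices. The transported $Z$ and its time derivative are $O(\La^C)$ in every $L^p$ with $p<\infty$, and so the same is true for $\nabla\Theta$. Thus $\Theta$ and $\partial_t\Theta$ are $O(\La^C)$ in every such $L^p$, and \eqref{negl} finishes the proof. \qed

\subsection{Proof of Proposition \ref{P4}}

We use the momentum identity with a compressible field that dilates the core. Let
\[
\cY(y)=\frac y{|y|^2F^2}\int_0^{|y|}\varrho^2(F^2)'(\varrho)\,d\varrho .
\]
Recall that $F=1-\frac12|y|^{-2}+O(|y|^{-4})$ at infinity, and that this expansion may be differentiated. So $\cY$ is a smooth gradient, with $|\nabla^k\cY|\le C(1+|y|)^{-1-k}\log(2+|y|)$ and $\dv\cY=2|y|^{-2}+O(|y|^{-3})$. Let $\cS_2$ be the analogue of $\cS$ on $\R^2$, with $\ep=1$.

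\begin{lemma}\label{L6}
If $\Psi$ is as in Proposition \ref{P1}$(iii)$, then $|\cS_2(\Psi;\cY)+P-\pi|\le C\ee_0$.
\end{lemma}

\begin{proof}
By \eqref{core1} we may replace $P$ by $\frac12\int_{\R^2}(1-|\Psi|^2)^2$. The expression then vanishes at $\Psi=U$. Now $\cS_2(\Psi;\cY)$ is the first variation of the energy at $\Psi$ in the direction $\cY\cdot\nabla\Psi+\frac12(\dv\cY)\Psi$. Since $\dv(F^2\cY)=y\cdot\nabla F^2$, at $U$ this direction is $y\cdot\nabla U$. By scaling, the linearized Ginzburg--Landau operator maps $y\cdot\nabla U$ to $2(1-F^2)U$, which is minus the gradient of $P$. So the terms linear in $\psi$ cancel, first for compactly supported $\psi$ and then by truncation. What remains is
\[
\int\nabla\cY:\nabla\psi\otimes\nabla\psi+G|\psi|^2+\big(\tfrac14\dv\cY+\tfrac12\big)(|\Psi|^2-F^2)^2,
\]
where $G=\frac12F^2\dv\cY-\frac14\Delta\dv\cY+F^2-1=O(|y|^{-3})$. We conclude by \eqref{core1}.
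\end{proof}

By a partition of unity we may assume that $\sigma$ is supported in a proper arc of one filament. On that arc we choose a parallel frame depending smoothly on $t$. We may also assume $t_1\ge\La\ep^2$, since otherwise the claim is trivial. Call a slice \emph{good} if $\ee\le c_0$.

{\bf 1.} We first control the motion of the core at its own scale. Let
\[
\mu(s,t)=\frac1\pi\int_D\chi\,y\;\tau\cdot Ju\,dy,\qquad\mathfrak h=\sqrt{\La\ee}+\ee .
\]
On good slices, Proposition \ref{P1}$(iii)$ gives $|\mu-w|\le C\ep\sqrt{\La\ee}$. On all slices, Proposition \ref{P1} and Lemma \ref{L1} give
\begin{equation}\label{hh}
\int_D|\partial_sv|\big(|\nabla_yv|+|A||v|\big)+\big|\nabla_y|u|^2\big|+|(ju-j^*)_\perp|\ \le\ C\mathfrak h .
\end{equation}
Since $\dv Ju=0$, $\partial_s\mu$ is an integral, with bounded coefficients, of the quantities
\[
i\partial_su\cdot\partial_{y_l}u=i\partial_sv\cdot\partial_{y_l}v+\tfrac12\big(\partial_s|u|^2\partial_{y_l}\phi-\partial_{y_l}|u|^2\partial_s\phi\big).
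\]
As $|\partial_s\phi|\le C$, we obtain $|\partial_s\mu|\le C\mathfrak h$.

Next apply \eqref{laws} to the solenoidal fields $\vartheta(s,t)\,m^{-1}\nabla_y^\perp(\chi y_k)$. In the sense of distributions,
\[
\La\,\partial_t\mu=\partial_sG_1+G_2,\qquad|G_2|\le\La^C(1+\ee).
\]
The flux $G_1$ is an integral over $D$ of $\partial_sv\cdot\partial_{y_l}v$, $\partial_{y_l}\phi\;(iv\cdot\partial_sv)$ and $(ju)_l$. Its coefficients are bounded, because the label $s$ of a fixed point of space changes at rate $O(h^2)$. Their $s$-derivatives are $O(\La^C)$. We may therefore replace $ju$ by $ju-j^*$ in $G_1$, putting the difference into $G_2$. Then $|G_1|+\ep|G_2|\le C\mathfrak h$ by \eqref{hh}.

Take a smooth partition of unity $\vartheta_Q(s,t)$ for $0\le t\le t_1$, subordinate to rectangles $Q$ of bounded overlap, with sides comparable to $\ep$ and $\La\ep^2$. Let $\ee_Q$ be the mean of $\ee$ over a comparable rectangle containing $Q$ and its neighbours. Let $y_Q$ be the projection on $\{|y|\le r/4\}$ of the mean of $\mu$ over $Q$.

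The two bounds above give a parabolic Poincar\'e inequality on each of these rectangles. At a fixed time, $\mu$ differs from a smooth $s$-average by at most $C\ep$ times the $s$-mean of $\mathfrak h$. That average oscillates in time by at most $C\ep$ times the mean of $\mathfrak h$ over the rectangle. Put $\Delta_Q=\min(1,|w-y_Q|/\ep)$ on good slices, and $\Delta_Q=0$ elsewhere. For neighbours $Q,Q'$ we obtain
\begin{equation}\label{poinc}
\frac1{|Q|}\int_Q\Delta_Q^2\le C\La\ee_Q,\qquad|y_Q-y_{Q'}|\le C\ep\big(\sqrt{\La\ee_Q}+\ee_Q\big).
\end{equation}

{\bf 2.} We apply \eqref{laws} to the normal field
\[
\cX=\sigma\sum_Q\vartheta_Q\cX_Q,\qquad\cX_Q=\ep\,\chi(y-y_Q)\,\cY\Big(\frac{y-y_Q}\ep\Big).
\]
By Proposition \ref{P1}$(ii)$, the terms $\La\int\cX\cdot ju$ at $t=0$ and $t=t_1$ are negligible. We estimate the other terms slice by slice. From now on, norms refer to the variable $y/\ep$.

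Consider first the part of $\cS(u;\cX_Q)$ that contains no $s$-derivative. On a slice that is not good, both this part and $P-\pi$ are $O(\La+\ee)=O(\La\ee)$. On a good slice, replace $u$ by $v$ and $m$ by $m(y_Q)$. The result is $m(y_Q)\,\cS_2(\Psi;\cY')$, where $\cY'$ is a translated truncation of $\cY$. The derivatives of $\cY'-\cY$ of orders one to three are $O(\Delta_Q+\ep\La^C)$ in $L^2\cap L^\infty$. Since $\cS_2(U;\cdot)=0$, Lemma \ref{L6}, \eqref{core1} and \eqref{core2} give
\begin{equation}\label{mainP}
m(y_Q)\,\cS_2(\Psi;\cY')=-m(0)(P-\pi)+O(\ee+\Delta_Q^2).
\end{equation}
Here we also used $|y_Q|\le C(\sqrt\ee+\Delta_Q)$.

The two replacements create errors of two kinds. The first is $O(\int|\nabla_y\cX_Q||A|^2|u|^2dy)$, which is negligible. The others carry a factor $\ep$. They pair a kernel of size $O(\La^C)$ in $L^2\cap L^\infty$ with one of the rescaled densities $\nabla_y v\otimes\nabla_y v$, $jv$, $|v|^2-1$, $|v|^4-1$. Replacing $v$ by $U_{y_Q}$ in them costs $\ep\La^C(\sqrt\ee+\Delta_Q)$. For $v=U_{y_Q}$ they are $O(\ep^2\La^C)$. Indeed, the terms of first order in $\kappa$ are odd in $y-y_Q$. The term of first order in $A$ is a multiple of $\int\nabla_y\phi\cdot(\nabla_y\cX_Q\,jU_{y_Q})$, which vanishes because $\nabla_y\cX_Q\,jU_{y_Q}$ is azimuthal with radial amplitude. So \eqref{mainP} holds for the original terms.

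{\bf 3.} The remaining terms on a slice are
\[
\frac\La2\int_Dm\,\partial_t\cX\cdot ju\,dy,\qquad\int_D\frac1m\Big((\partial_s\cX\cdot\nabla u)\cdot\partial_su+\frac14\,\partial_s\dv\cX\;\partial_s|u|^2\Big)dy .
\]
If the derivative falls on $\sigma$, on $m$ or on the frame, the term is negligible. The motion of the coordinates adds to $\partial_t\cX_Q$ a term $\dot y\cdot\nabla_y\cX_Q$, with $\dot y$ smooth. It is treated like the errors in Step 2, since $\nabla\cY$ is even and $jU$ is odd.

If the derivative falls on $\vartheta_Q$, we use $\sum\partial\vartheta_Q=0$. We obtain a field $\cZ$ which is a bounded combination of the differences $(\cX_Q-\cX_{Q'})/\ep$ between neighbours. It is a gradient in $y$. Translating the truncated $\cY$ by $p$ changes it by $O(\min(|p|,|p|^{1/2}))$ in $L^2$. So \eqref{poinc} gives, with $\delta_Q=\sqrt{\La\ee_Q}$,
\[
\|\cZ\|_{H^1}\le C\delta_Q,\qquad\|\cZ\|_{W^{1,\infty}}\le C\min(1,\delta_Q),\qquad\|\cZ\|_{L^1}\le\La^C(\delta_Q+\ee_Q).
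\]
The terms with $\partial_s\vartheta_Q$ that contain $\partial_sv$ are at most $C\min(1,\delta_Q)\sqrt{\ee(\La+\ee)}$. The other terms with $\partial_s\vartheta_Q$ carry an extra factor $\ep\La^C$. After rescaling, the term with $\partial_t\vartheta_Q$ is $\int m\,\cZ\cdot ju$. If the slice is not good, it is $O(\delta_Q\sqrt{\La+\ee}+\La+\ee)$. If the slice is good, we use $\int\cZ\cdot jU_w=0$ and \eqref{core2} to bound it by $C\delta_Q\sqrt\ee+\ep\La^C(\delta_Q+\ee_Q)$. All these terms are $O(\La(\ee+\ee_Q))$.

We now integrate in $(s,t)$. By \eqref{mainP}, \eqref{poinc} and the bounded overlap, the proposition follows. \qed

\section{Proofs of the variational estimates}\label{S3}

\subsection{Tools}

Let $O$ be an open subset of a fixed disc, and $E=\int_Oe_\ep(v)$. If $E\le\ep^{-1/25}$, we apply \cite[Theorems 4.1 and 6.1]{SS} with balls of total radius $\ep^{1/5}$. This gives points $a_i$ and integers $k_i$ with
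\begin{equation}\label{balls}
\Big\|Jv-\pi\sum k_i\delta_{a_i}\Big\|_{W^{-1,1}(O)}\le C\ep^{1/5}(1+E),\qquad\pi\sum|k_i|\le\frac{4E}{3\La}.
\end{equation}
If $E\le1$, then by \cite[Theorem 1.1]{JSp1}
\begin{equation}\label{small}
\|Jv\|_{W^{-1,1}(O)}\le C\ep E .
\end{equation}
If $E\ge\ep^{-1/25}$, then $\|jv\|_{L^1}\le C\ep^{1/50}E$. We combine the three cases, mollify the test function and use $\|Jv\|_{L^1}\le E$. For every $v$, and every $\varphi$ vanishing on $\partial O$, we obtain
\begin{equation}\label{jac}
\Big|\int_O\varphi\,Jv\Big|\le C\big(\La^{-1}\|\varphi\|_\infty+\ep^c\|\varphi\|_{C^{0,1/4}}\big)\int_Oe_\ep(v),
\end{equation}
with an absolute exponent $c$. The same holds for $\tilde Jv$ and, by slicing, in three dimensions.

For $\Psi:\R^2\to\C$ let $\cE(\Psi)=\lim_{\varrho\to\infty}\int_{|y|<\varrho}(e_1(\Psi)-e_1(U))$. Let
\[
\|\psi\|_*^2=\int|\nabla(\psi\bar U)|^2+(1-F^2)|\nabla\psi|^2 .
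\]
Let $\mathsf d(\Psi)$ be the infimum of $\|\Psi'-U\|_*+\||\Psi'|^2-F^2\|_{L^2}$ over all translates and phase shifts $\Psi'$ of $\Psi$. Theorem 1 of \cite{GPS} states that there is $c_*>0$ such that
\begin{equation}\label{gps}
\cE(\Psi)\ge c_*\,\mathsf d(\Psi)^2\qquad\text{whenever }\mathsf d(\Psi)<c_* .
\end{equation}
It is also shown there that $\|(1+|y|)^{-p}\psi\|_{L^2}\le C_p\|\psi\|_*$ for $p>1$. We need a version in which the energy, rather than the distance, is assumed small.

\begin{lemma}\label{L7}
Let $\varrho$ be large, let $\Psi\in H^1_{\rm loc}$ equal $e^{i\theta}$ for $|y|\ge\varrho$, and assume $\cE(\Psi)<c_*^3/4$. Then $\cE(\Psi)\ge c_*\mathsf d(\Psi)^2$.
\end{lemma}

\begin{proof}
For large $\varrho$, the energy in $\{|y|<\varrho\}$ has a unique critical point with boundary data $e^{i\theta}$, by Pacard and Rivi\`ere \cite[Theorem 10.2]{PR}. Let $\Psi^0=\min(F/F(\varrho),1)e^{i\theta}$. Both $\cE(\Psi^0)$ and $\mathsf d(\Psi^0)$ tend to $0$ as $\varrho\to\infty$. The heat flows in the disc issued from $\Psi$ and from $\Psi^0$ converge in $H^1$ to the critical point. So $\Psi^0$ is joined to $\Psi$ by an $H^1$-continuous path on which $\cE<c_*^3/4$. We may take $c_*$ small, so that only a bounded set of translations competes when $\mathsf d<c_*$. Then $\min(\mathsf d,c_*)$ is continuous along the path. By \eqref{gps} it never equals $c_*/2$, and hence $\mathsf d(\Psi)<c_*/2$.
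\end{proof}

\subsection{Proof of Proposition \ref{P1}}

We rescale $D$ to the unit disc, and write $\ep$ for $\ep/r$ in this proof. Put $\Sigma=\int_De_\ep(v)-E_0$ and $v'=e^{-i\theta}v$. Let $\cA(\varrho_1,\varrho_2)$ be the energy of $v'$ in $\{\varrho_1<|y|<\varrho_2\}$.

{\bf 1.} On a regular slice, \eqref{balls} gives a point $w_0$ with $|w_0|\le1/8$ and $\|Jv-\pi\delta_{w_0}\|_{W^{-1,1}}\le\ep^{1/7}$. Let $j_D$ be the current of the canonical harmonic map in the disc with a vortex at $w_0$, so that $j_D=j_0(\cdot-w_0)+O(|w_0|)$. Let $\cB=\{|y-w_0|<\ep^c\}$. Then \cite[Theorem 2]{JSp2} states that
\begin{equation}\label{JSp}
\int_{D\setminus\cB}e_\ep(|v|)+\frac14\Big|\frac{jv}{|v|}-j_D\Big|^2\le\Sigma-\pi\log(1-|w_0|^2)+\ep^c .
\end{equation}
Put $\Sigma_0=\Sigma+4\pi|w_0|^2+2\ep^c$. Then $\Sigma_0\ge|w_0|^2+\ep^c$ and $\cA(\frac12,1)\le C\Sigma_0$.

We use the following gluing. Suppose that on the circle $|y|=\varrho$ the map $v'$ has degree zero and $\mathcal O:=\varrho\oint e_\ep(v')\le C\La$. Outside this circle, interpolate the phase of $v'$ linearly to its mean over $\varrho<|y|<2\varrho$, and interpolate its modulus to $1$ in a layer of width $\ep$. Multiplying by $e^{i\theta}$, we get an extension $\Psi_\varrho$ of $v|_{\{|y|<\varrho\}}$. It is a constant multiple of $e^{i\theta}$ for $|y|>2\varrho$, and its energy in the annulus is at most $\pi\log2+C(\mathcal O+\ep^2/\varrho^2)$.

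The degree of $v'$ is zero on most circles, since $Jv$ is close to $\pi\delta_{w_0}$. So we can glue at some $\varrho\in(\frac12,1)$ with $\mathcal O\le C\Sigma_0$. Let $E'=\int e_\ep(|\Psi_\varrho|)$. By the coarea formula, $\{|\Psi_\varrho|\le\upsilon\}$ is covered by discs of total radius $C\ep E'(1-\upsilon)^{-2}$. The lower bound of Sandier \cite{Sa} for maps into the circle on perforated domains gives
\[
\frac12\int_{\{|\Psi_\varrho|>\upsilon,\ |y|<4\}}\Big|\nabla\frac{\Psi_\varrho}{|\Psi_\varrho|}\Big|^2\ge\pi\log\frac{(1-\upsilon)^2}{C\ep E'} .
\]
Integrate against $2\,d\upsilon$ on $(\frac12,1)$, and use $(2\upsilon-1)_+\le\upsilon^2$. Comparing with the total energy of $\Psi_\varrho$, we find
\[
E'+\int_{\{|\Psi_\varrho|\le1/2\}}\frac{|j\Psi_\varrho|^2}{2|\Psi_\varrho|^2}\le C(1+\Sigma_0)+\pi\log E' .
\]
Together with \eqref{JSp}, this proves the first bound in $(i)$, with $\Sigma_0$ in place of $\ee_0$.

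Let $c_2$ be a small constant. If $\Sigma_0\ge c_2$, we take $w=w_0$. For $C_1\ge4\pi+1$ we then have $\ee_0>\Sigma_0/2\ge c_0:=c_2/2$, and the rest of $(i)$ and $(ii)$ follows from \eqref{JSp}. From now on we assume $\Sigma_0<c_2$.

{\bf 2.} We remove the error $\ep^c$ from \eqref{JSp}. Let $N$ be large and $\cA=\cA(2^{-N},1)$. If $c_2$ is small in terms of $N$, then $|w_0|\le2^{-N-2}$ and $\cA$ is small. Choose $\varrho\in(2^{-N},1)$ with $\mathcal O\le C\cA/N$. On the annulus,
\[
e_\ep(v)=e_\ep(v')+j_0\cdot jv'+\frac{|v|^2}{2|y|^2}.
\]
Extend $v'$ to the inside of the circle with energy $O(\mathcal O)$. The integral of $j_0\cdot jv'$ over $\{\varrho<|y|<1\}$ then equals $-2\int\log\max(|y|,\varrho)\,Jv'$, which is $o(\cA)$ by \eqref{jac}. Thus, with $\cE$ and $\mathsf d$ computed in the variable $y/\ep$,
\[
\cE(\Psi_\varrho)+\cA(\varrho,1)\le\Sigma+C\cA/N+C_N\ep^2 .
\]
Lemma \ref{L7} applies to $\Psi_\varrho$. Let $w_1$ be a translation that realizes $\mathsf d(\Psi_\varrho)$ up to a factor $2$. It lies within $2\ep^c$ of $w_0$, because the potential energy outside $\cB$ is small. Hence
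\[
\cA(2^{-N},\varrho)\le C\,\mathsf d(\Psi_\varrho)^2+C_N(|w_1|^2+\ep^2),
\]
with $C$ independent of $N$. Fixing $N$ large, we conclude that
\begin{equation}\label{sharpA}
c\,\cA\le\Sigma+C(|w_1|^2+\ep^2).
\end{equation}

Now reflect $v'$ across the unit circle and glue at a radius in $(1,2)$. This gives an extension $\Psi$ of the whole of $v$, with $\cE(\Psi)\le\Sigma+C\cA+C\ep^2$. Let $w$ be a translation realizing $\mathsf d(\Psi)$ up to a factor $2$. Comparing moduli shows $|w-w_1|\le C\ep$. For $C_1$ large, \eqref{sharpA} and Lemma \ref{L7} give the lower bound on $\ee_0$, and $\mathsf d(\Psi)^2\le C\ee_0$.

{\bf 3.} Pass to the variable $(y-w)/\ep$ and write $\Psi=U+\psi$. The quantities
\[
\|(\nabla-i\,jU)\psi\|_{L^2},\qquad\|(1+|y|)^{-5/4}\psi\|_{L^2},\qquad\|(1+|y|)^{-1}\psi\|_{L^4}
\]
are bounded by $C\|\psi\|_*$, the last one by Sobolev's inequality on dyadic annuli. This gives $(i)$ and \eqref{core1}. Put $\tilde v=1+\bar U\psi$, so that
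\[
\Psi=U\tilde v+(1-F^2)\psi,\qquad|\tilde v|^2-1=|\Psi|^2-F^2-(1-F^2)|\psi|^2 .
\]
Thus $\int e_1(\tilde v)\le C\ee_0$, and
\begin{gather*}
\|\nabla\Psi-\tilde v\nabla U\|_{L^2}\le C\sqrt{\ee_0},\\
\big\|j\Psi-jU-j\tilde v-(|\tilde v|^2-1)jU\big\|_{L^1}\le C\sqrt{\ee_0}.
\end{gather*}
These imply \eqref{core2} and the splitting in $(ii)$. On the rescaled slice, $\|(|\tilde v|^2-1)jU\|_{L^1}\le C\sqrt{\La\ee_0}$. So \eqref{small}, applied to $\tilde v$, gives the bound on the Jacobians. Finally,
\[
|(j-\tilde\jmath)\Psi-(j-\tilde\jmath)U|\le C\big||\Psi|^2-F^2\big||\nabla\Psi|+C(1-F^2)|j\Psi-jU|,
\]
whose integral over the rescaled slice is $O(\sqrt{\La\ee_0})$. \qed

\begin{corollary}\label{C2}
On every slice, and for every normal vector $\ell$,
\begin{gather}
\int_D|y|^2|(\nabla_y-ij_0)v|^2+\int_{|y|>r/7}e_\ep(e^{-i\theta}v)+\int_{|v|\le1/2}\frac{|y|^2}{r^2}|\nabla_yv|^2\le C\ee,\label{s1}\\
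\int_D(\ell\cdot y)\frac{|\nabla_yv|^2}2=\Big(E_0-\frac\pi2\Big)\ell\cdot w+\int_D\nabla_yq_\ell\cdot jv+O(|\ell|\ee),\label{s2}\\
\int_D(\ell\cdot y)\frac{(1-|v|^2)^2}{4\ep^2}=\frac\pi2\,\ell\cdot w+O(|\ell|\ee).\label{s3}
\end{gather}
Moreover, if $\|G\|_{L^p(\Omega)}\le\La^C$ for some fixed $p>\max(2,\frac1{1-\alpha})$, then
\begin{equation}\label{negl}
\int_\Omega|G|\,\big|1-|u|^2\big|\quad\text{is negligible.}
\end{equation}
\end{corollary}

\begin{proof}
On slices that are not regular, the first three estimates are immediate. On regular slices, \eqref{s1} and \eqref{s3} follow from Proposition \ref{P1}$(i)$, the radial symmetry of $|U_w|$, and the identity $|y||j_0(y-w)-j_0(y)|=|w|/|y-w|$. Estimate \eqref{negl} follows from $(i)$ and $\|1-|U_w|^2\|_{L^{p'}}\le C\ep^{2-2/p}$.

For \eqref{s2}, write $\ell\cdot y=\ell\cdot w+\ell\cdot(y-w)$. The first part contributes $(E_0-\frac\pi2)\ell\cdot w+O(|\ell|\ee)$. In the second part we insert
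\[
\tfrac12|\nabla_yv|^2=\tfrac12|\nabla_wv|^2+\big(1-\tfrac12|v|^2\big)|jU_w|^2+jU_w\cdot(jv-jU_w).
\]
By $(i)$ and radial symmetry, the first two terms give
\[
\frac12\int_D\frac{\ell\cdot(y-w)}{|y-w|^2}+O(|\ell|\ee)=-\frac\pi2\,\ell\cdot w+O(|\ell|\ee).
\]
The field $\ell\cdot(y-w)\,jU_w-(\ell\cdot y)j_0$ is $O(|\ell|)$ in $L^\infty$ and $O(|\ell|\sqrt\ee)$ in $L^2$. By $(ii)$ and \eqref{pq}, the third term therefore gives $\int\nabla_yq_\ell\cdot(jv-jU_w)+O(|\ell|\ee)$. Since $\dv jU_w=0$, the integral $\int\nabla_yq_\ell\cdot jU_w$ is a boundary term, equal to $-\frac\pi2\ell\cdot w+O(|\ell|\ep^2\La^C)$. This proves \eqref{s2}.
\end{proof}

\subsection{Proof of Proposition \ref{P2}}

We first replace $ju$ by $\tilde\jmath u$. This costs $O(\ep\La^C)$, which suffices for \eqref{lin0}. Under the additional hypothesis the cost is negligible. This follows from Proposition \ref{P1}$(ii)$, \eqref{negl} and \eqref{morrey}, because $(j-\tilde\jmath)U_w$ is odd about $w$.

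Next we remove the vertical flux of $Z$. Let $\varphi_0(x)$ be a fixed smooth function with integral one and compact support in $\omega\setminus\{0\}$. On a vertical circle outside $\cT$ we have $|\int\tilde\jmath v\cdot e_z\,dz|\le C\int e_\ep(v)\,dz$. Indeed, the left side vanishes when the right side is small, and otherwise the Cauchy--Schwarz inequality applies. Hence $\int\varphi_0e_z\cdot(\tilde\jmath u-j^*)=O(\cD)$. Subtracting from $Z$ a multiple of $\varphi_0e_z$ of size $O(h)$, we may assume that $\int Z\cdot e_z=0$.

This flux is the only cohomological obstruction in a solid torus. So $Z=\curl Y$ with $Y\in W_0^{1,4}(\Omega)$ and $\|Y\|_{C^{0,1/4}}\le C\|Z\|_{L^4}\le C/h$, see \cite{CM}. In $\cT$ the homotopy formula gives $Y=\nabla\Xi+(Y\cdot\tau)(0,s)\nabla s+\hat Y$, where $\Xi=\int_0^1Y(\varrho y)\cdot y\,d\varrho$ and
\begin{equation}\label{homot}
\hat Y=\hat Y_s\nabla s+\Big(\int_0^1\varrho\,(Z\cdot\tau)(\varrho y)\,d\varrho\Big)y^\perp .
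\end{equation}
Thus $Z=\curl(Y_{\rm in}+Y_{\rm out})$, where
\[
Y_{\rm in}=\chi\big((Y\cdot\tau)(0,s)\nabla s+\hat Y\big),\qquad Y_{\rm out}=(1-\chi)Y-\Xi\nabla\chi .
\]
Both fields have curl $O(\La^C)$. By \eqref{negl}, up to a negligible error,
\[
\frac12\int Z\cdot(\tilde\jmath u-j^*)=\int Y_{\rm out}\cdot\tilde J(u\overline{u^*})+\int Y_{\rm in}\cdot\tilde Jv-\pi\int_\Gamma Y\cdot\tau .
\]
The first term is $O(h\cD)$, by \eqref{jac} and \eqref{s1}. The quantity $\int_D\chi\,\tau\cdot\tilde Jv-\pi$ is negligible on regular slices by Proposition \ref{P1}$(ii)$, and is $O(\ee/\La)$ on the others by \eqref{jac}. The right-hand side therefore equals $\int\chi\hat Y\cdot\tilde Jv+O(h\cD)$.

Since $|\hat Y|\le C|y|/h$, the Cauchy--Schwarz inequality, \eqref{s1} and Proposition \ref{P1}$(i)$ give \eqref{lin0}. For \eqref{lin1}, the second term of \eqref{homot} contributes at most
\[
C\|Z\cdot\tau\|_\infty\int_{\cT\cap\{|v|\le1/2\}}|y||\nabla_yv||\partial_sv|\le Ch\|Z\cdot\tau\|_\infty\cD .
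\]
On regular slices, $\int_D\chi\hat Y_s\,\tau\cdot\tilde Jv-\pi\hat Y_s(w)$ is negligible, by \eqref{morrey}, Proposition \ref{P1}$(ii)$ and the symmetry of $\tilde JU_w$. On the other slices it is $O(\ee/\La)$. \qed

\subsection{Proof of Lemma \ref{L3}}

Let $\chi_1=\chi(2y)$. Up to a negligible error, $\mathsf n-\pi$ equals $-\frac12\int_D\nabla_y^\perp\chi_1\cdot j(u\overline{u^*})$. The $s$-derivative of this function involves only $J(u\overline{u^*})$ on the support of $\nabla\chi_1$, so it is $O(\La^C\ee)$ by \eqref{s1}. Hence $\mathsf n$ differs from its running mean over arcs of length $\ep^\varsigma$ by a function that is negligible in $L^1$. Chebyshev's inequality gives the first assertion.

The difference between the mean of $\mathsf n$ over such an arc and its mean over the whole filament is $\int\vartheta'\,\mathsf n\,ds$, where $|\vartheta|\le1$ and $|\vartheta'|\le2\ep^{-\varsigma}$. Since $\dv Ju=0$, this equals $-\int\vartheta\,\nabla\chi_1\cdot Ju$. Apply \eqref{jac} in the planes $(y_l,s/N)$, where $1\le N\le\La$. If $\varsigma$ is smaller than the exponent in \eqref{jac}, the difference is at most
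\[
Ch\int_{\{r/13<|y|<r\}}\big(N|\partial_su|^2+N^{-1}e_\ep(u)\big)+o(1).
\]

If $\cD\le c_1$, then $\int_\cT|\partial_su|^2\le C(c_1+h^2)$. The choice $N=\sqrt{\La/c_1}$ makes the difference $O(\sqrt{c_1})$, while the mean over the filament is $\pi+o(1)$. For the initial data we take $N=1$ and use \eqref{h2}. The mean over the filament is again $\pi+o(1)$. Indeed $\int\mathsf n\,ds=\int\chi_1\nabla s\cdot Ju$ and $\nabla s=d_je_z+O(h)$, so \eqref{jac} and \eqref{h1} apply. \qed

\subsection{Proof of Proposition \ref{P3}}

The field $Z=\frac\La2V$ has $|Z\cdot\tau|\le C$ in $\cT$. By \eqref{lin1},
\begin{equation}\label{expI}
I_{\zeta,M}(u)=\pi\La\int_\Gamma V_0\cdot(w\times\tau)+\frac\pi2M\La\int_\Gamma|w|^2+O(h\cD).
\end{equation}
The same expansion holds for $Z=\curl(\varphi e_z)$, where $\varphi$ is supported in $\cT_{2r}$ and equals
\[
\frac\La2\Big(h\zeta_j^\perp\cdot(x-hg_j)+\frac{d_jM}2|x-hg_j|^2\Big)
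\]
in the $j$-th tube of $\cT$. This proves the first assertion.

Next, $e_\ep(u)=e_\ep(v)+A\cdot ju-\frac12|A|^2|u|^2$, with three-dimensional densities. In $\cT$ the volume element is $(1-\kappa\cdot y)\,dy\,ds$. We use \eqref{s2} and \eqref{s3} with $\ell=\kappa$, together with \eqref{negl} and \eqref{EU}, to find
\[
E_\ep(u)-H_\ep(g)=\mathcal Q-E_0\int_\Gamma\kappa\cdot w+\int Z\cdot(ju-j^*)+O(h\cD),
\]
where
\begin{gather*}
\mathcal Q=\int_\Gamma\Big(\int_De_\ep(v)-E_0\Big)ds+\frac12\int_\cT|\tau\cdot\nabla v|^2+\int_{\Omega\setminus\cT}e_\ep(v),\\
Z=A-\frac{1_\cT}m\nabla_yq_\kappa=j^*-\frac{1_\cT}m\nabla_y^\perp\Big(\log\frac{|y|}r-p_\kappa\Big).
\end{gather*}
The field $Z$ is solenoidal. We have $\int Z\cdot e_z=O(h)$, because $j^*$ has no vertical circulation for $|x|\ge Ch$. By Lemma \ref{L1}, $Z$ satisfies the other hypotheses of Proposition \ref{P2}, with $|Z\cdot\tau|\le C$ in $\cT$ and $Z=R$ on $\Gamma$. With \eqref{bR} we obtain
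\[
E_\ep(u)-H_\ep(g)=\mathcal Q+2\pi\int_\Gamma b\cdot(w\times\tau)+O\Big(h\cD+\La\int_\Gamma|w|^2\Big).
\]

For $\zeta=\partial_tg$, the normal parts of $V_0$ and $-2h^2b$ agree up to $O(\ep^2)$. So the linear terms cancel when we add \eqref{expI}. Clearly $\mathcal Q\le C\cD$. On slices with energy above $\frac54\pi\La$ we have $\int_De_\ep(v)-E_0\ge c\,\ee_0$. By Lemma \ref{L3}, the other slices that are not regular have negligible total length. Hence
\[
\mathcal Q\ge c\,\cD-C\La\int_\Gamma|w|^2-C\ep^{2\alpha}.
\]
The constants in front of $\La\int|w|^2$ in the last two displays do not depend on $M$. Taking $M$ large, and then $\ep$ small, gives \eqref{coer}. \qed

\section{The Biot--Savart law}\label{S4}

We first check \eqref{Ham}. Since $K_a$ is even, a displacement $w$ of $\Gamma_f$ changes the first term of $H_\ep$ by $2\pi\int\curl Y^a_f\cdot(w\times\tau)$. For the second term, replace the filaments by a smooth vorticity supported near the axis. That term then equals $\frac12\int|j^*|^2-\frac12\int Y^0\cdot\curl j^*$. If the vorticity changes by $\curl\xi$, with $\xi$ compactly supported, then $j^*$ changes by $\xi$ plus a gradient. So the second term changes by $\int(j^*-\curl Y^0)\cdot\xi=\int\nabla\beta\cdot\xi$, and this formula passes to the limit of filaments. The total variation is $2\pi\int b_f\cdot(w\times\tau)$, which is \eqref{Ham}.

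\subsection{Proofs of Lemmas \ref{L1} and \ref{L2}}

\begin{proof}[Proof of Lemma \ref{L1}]
The first bounds are read off from the Biot--Savart integral. That integral also gives $j^*\cdot e_z=O(1)$ on $\partial\cT_{2r}$. In $\cT_{2r}$ the field $R=j^*-j_0-\nabla q_\kappa$ is curl free. Since $\dv j_0=-\kappa\cdot j_0/m$ and $\Delta_yq_\kappa=\kappa\cdot j_0$, we have $|\dv R|\le Ch^2(1+|\log(|y|/r)|)$, which is $O(1)$ in $L^\La$. Let $N$ be the Newtonian potential of $1_{\cT_{2r}}\dv R$. Then $|\nabla N|\le C$ and $\|\nabla^2N\|_{L^\La}\le C\La$.

The field $R-\nabla N$ is harmonic. On $\partial\cT_{2r}$ it is $O(1/h)$, with vertical component $O(1)$. The maximum principle and interior estimates give the three bounds. For the last assertion, differentiate the equations for $R$ in $s$ or $t$. In the coordinates $(y,s)$, their coefficients and boundary values are smooth, and the derivatives of $\dv R$ obey the same logarithmic bound.
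\end{proof}

\begin{proof}[Proof of Lemma \ref{L2}]
Let $b^\rho$ and $H^\rho$ be defined like $b$ and $H_\ep$, with $\rho$ in place of $a$. Let $X(s)$ parametrize a filament, and put $\Delta=X(s)-X(0)$. Then
\[
|\Delta|^2=s^2+O(s^4),\qquad\Delta\times\tau(s)=\tfrac12s^2\,\tau\times\kappa+c_3s^3+O(s^4).
\]
The cubic term is odd. Up to errors $O(\rho^2|\log\rho|\La^C)$, we therefore have
\begin{equation}\label{rhoder}
\rho\,\partial_\rho b^\rho=-\tfrac12\tau\times\kappa,\qquad\rho\,\partial_\rho H^\rho=-\pi|\Gamma| .
\end{equation}

Let $\langle\cdot\rangle_\rho$ denote the mean over $|y|=\rho$, and let $\rho\to0$ with $\ep$ fixed. Expanding $|\Delta-y|^2=|\Delta|^2+\rho^2-s^2\kappa\cdot y+O(\rho|s|^3)$, we find $\langle Y^0\rangle_\rho-Y^\rho\to0$ and
\[
\langle j^*\rangle_\rho-b^\rho\to\frac38\int_\R\frac{s^2\,ds}{(s^2+1)^{5/2}}\;\tau\times\kappa=\frac14\,\tau\times\kappa .
\]
On the other hand, Lemma \ref{L1} gives
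\begin{equation}\label{avg}
\langle j^*\rangle_\rho=\langle A\rangle_\rho=R+\tfrac12\big(\log(r/\rho)+\tfrac12\big)\tau\times\kappa+o(1).
\end{equation}
Together with \eqref{rhoder}, this proves \eqref{bR}. Integration by parts gives $\frac12\int_{\Omega\setminus\cT_\rho}|j^*|^2=H^\rho+o(1)$. By \eqref{rhoder}, $H_\ep(g)$ equals
\[
\lim_{\rho\to0}\Big(\frac12\int_{\Omega\setminus\cT_\rho}|j^*|^2+\pi|\Gamma|\log\frac\rho a\Big)
\]
up to $O(\ep^2\La^C)$. This limit is the right-hand side of \eqref{EU}.

Let $S$ be a smooth symmetric tensor, and $\operatorname{tr}_\perp S$ the trace of its normal block on $\Gamma$. In $mS:j^*\otimes j^*$ the terms of order $1/|y|$, with or without a logarithm, are odd. Hence, up to $O(\ep^2\La^C)$,
\begin{multline*}
\int S:\nabla U_g\otimes\nabla U_g\\
=\lim_{\rho\to0}\Big(\int_{\Omega\setminus\cT_\rho}S:j^*\otimes j^*+\pi\Big(\log\frac\rho a-\frac12\Big)\int_\Gamma\operatorname{tr}_\perp S\Big).
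\end{multline*}
Taking $S=\frac12\mathrm{Id}$ and adding the potential energy $\frac\pi2|\Gamma|$ completes the proof of \eqref{EU}.

Now let $S$ be the strain of $V$. Then $\operatorname{tr}_\perp S=-\tau\cdot\partial_sV$, whose integral is $\int_\Gamma\kappa\cdot V$. The tensor $j^*\otimes j^*-\frac12|j^*|^2\mathrm{Id}$ is divergence free off $\Gamma$. Its flux through $\partial\cT_\rho$ gives
\[
\int_{\Omega\setminus\cT_\rho}S:j^*\otimes j^*=-2\pi\int_\Gamma(\tau\times\langle A\rangle_\rho)\cdot V+\frac\pi2\int_\Gamma(\operatorname{tr}_\perp S-\kappa\cdot V)+o(1).
\]
The last integral vanishes, and \eqref{SU} follows from \eqref{avg} and \eqref{bR}. The two remaining claims hold because the leading term $(|U_g|^2-1)j_0$ of $jU_g-j^*$ is odd about the filament, both in normal and in horizontal planes.
\end{proof}

\subsection{Proofs of Lemma \ref{L5} and Theorem \ref{T2}}

\begin{lemma}\label{L8}
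Let $p\ge1$ and $\rho_f\ge c$. On bounded subsets of $H^{p+2}$,
\begin{equation}\label{B1}
B_\ep(f)_j=id_j\,\mathfrak m(-i\partial_z)f_j-2i\sum_{k\ne j}d_k\frac{f_j-f_k}{|f_j-f_k|^2}+hc_\omega+O(\eta)\quad\text{in }H^p .
\end{equation}
Here $\mathfrak m$ is real, $|\mathfrak m(k)|\le Ck^2$, and $\mathfrak m(k)\ge k^2/2$ for $|k|\le\ep^{-1/4}$. On bounded subsets of $H^{p+3}$,
\begin{equation}\label{B2}
B_\ep(f)=B_0(f)+hc_\omega+\eta B_1(f)+O(h^2)\quad\text{in }H^p .
\end{equation}
The derivatives of the remainders with respect to $f$ satisfy the same bounds.
\end{lemma}

\begin{proof}
The function $\beta_f$ depends smoothly on $hf$, so it contributes $hc_\omega+O(h^2)$. The rest of $B_\ep(f)_j$ is $-i\sum_kd_kT_{jk}$, where
\[
T_{jk}=h^2\int_\R\frac{N+h^2\big(f_k'(z+\xi)\wedge N\big)\,if_j'(z)}{(\xi^2+a^2+h^2|\Delta|^2)^{3/2}}\,d\xi .
\]
Here $\Delta=f_j(z)-f_k(z+\xi)$, $\Delta_0=f_j(z)-f_k(z)$ and $N=\Delta+\xi f_k'(z+\xi)=\Delta_0+N_1$, with
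\[
N_1=\int_0^\xi\xi'f_k''(z+\xi')\,d\xi'=O(\min(\xi^2,|\xi|)).
\]
All bounds below are in the algebra $H^p$, and they persist under differentiation in $f$.

Let $k=j$. Then $\Delta=O(|\xi|)$, so $T_{jj}=h^2\int N_1(\xi^2+a^2)^{-3/2}d\xi+O(h^4\La)$. The main term is $-\mathfrak m(-i\partial_z)f_j$, with
\[
\mathfrak m(k)=h^2\int_\R\frac{\cos k\xi+k\xi\sin k\xi-1}{(\xi^2+a^2)^{3/2}}\,d\xi .
\]
For $0<|k|\le1/a$ this is $h^2k^2(\log\frac1{a|k|}+O(1))$. This gives the stated bounds, as well as $|\mathfrak m(k)-k^2|\le Ch^2|k|^3$.

Let $k\ne j$, and put $Q=\xi^2+h^2|\Delta_0|^2$. Then
\[
(\xi^2+a^2+h^2|\Delta|^2)^{-3/2}=Q^{-3/2}\big(1+3h^2\xi\,\Delta_0\cdot f_k'(z)/Q+O(h^2)\big).
\]
The middle term is odd in $\xi$. Hence
\[
T_{jk}=\frac{2\Delta_0}{|\Delta_0|^2}+h^2\int_\R\frac{N_1}{Q^{3/2}}\,d\xi+O(h^2).
\]
The second term is $O(\eta)$. If $f$ is bounded in $H^{p+3}$, then $N_1=\frac12\xi^2f_k''+O(|\xi|^3)$, and this term equals $\eta f_k''+O(h^2)$.
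\end{proof}

\begin{proof}[Proof of Lemma \ref{L5}]
Let $\mathcal L=\Pi\nabla^2H_\ep(g)+M_0$, acting on the range of $\Pi$. It is symmetric, so the bounds of Lemma \ref{L8} extend to the pair $H^1,H^{-1}$ by duality and interpolation. For $M_0$ large, \eqref{B1} shows that $\langle\mathcal L\zeta,\zeta\rangle$ is comparable to $\|\zeta\|_{H^1}^2$. It also shows that $\mathcal L:H^{p+2}\to H^p$ is uniformly invertible for $-1\le p\le2l-1$, and that $\partial_t\mathcal L$ is bounded between these spaces.

With $\mathcal K=\pi^{-1}id\,\mathcal L$, the equation reads $\partial_t\zeta=\mathcal K\zeta-\pi^{-1}M_0\,id\zeta$. So $\zeta_l=\mathcal K^l\zeta$ satisfies $\|\partial_t\zeta_l-\mathcal K\zeta_l\|_{H^1}\le C\|\zeta\|_{H^{2l+1}}$. Since $\langle\mathcal L\zeta_l,\mathcal K\zeta_l\rangle=0$, the quantity $\langle\mathcal L\zeta_l,\zeta_l\rangle$ has a bounded logarithmic derivative. It is comparable to $\|\zeta\|^2_{H^{2l+1}}$.
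\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $g$ solve the ordinary differential equation $\partial_tg=\Pi B_\ep(g)$ with $g(0)=\Pi f(0)$. Let $\bar f=\Pi(f+htc_\omega+\eta f^1)$. The maps $B_0$ and $B_1$ are invariant under a common translation of the filaments. By \eqref{B2}, $\partial_t\bar f-\Pi B_\ep(\bar f)$ and its time derivative are therefore $O(h^2)$ in every $H^k$.

Fix $l\ge1$ and put $\xi=g-\bar f$. As long as $\|\xi\|_{H^{2l+3}}$ is small, Lemma \ref{L5} applies to $g$, and
\[
\|\partial_t^2\xi-\Pi B_\ep'(g)\partial_t\xi\|_{H^{2l+1}}\le C\big(\|\xi\|_{H^{2l+3}}+h^2\big).
\]
The ellipticity in \eqref{B1} gives
\[
\|\xi\|_{H^{2l+3}}\le C\big(\|\partial_t\xi\|_{H^{2l+1}}+\|\xi\|_{H^{2l+1}}+h^2\big).
\]
Initially $\xi=0$ and $\partial_t\xi=O(h^2)$. Duhamel's formula and Gr\"onwall's inequality now give $\|\xi\|_{H^{2l+3}}\le Ch^2$. So $g$ exists on $[0,T]$ and has the stated expansion. Since $l$ is arbitrary, $g$, $\partial_tg$ and $\partial_t^2g$ are bounded in every $H^k$. It follows that $(1-\Pi)B_\ep(g)$ and its time derivative are smaller than any power of $\ep$. Thus $g$ is a regular Biot--Savart motion.
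\end{proof}

\begin{thebibliography}{99}

\bibitem{BBH} F. Bethuel, H. Brezis and F. H\'elein, \emph{Ginzburg--Landau Vortices}, Birkh\"auser, 1994.

\bibitem{BMR} H. Brezis, F. Merle and T. Rivi\`ere, Quantization effects for $-\Delta u=u(1-|u|^2)$ in $\R^2$, \emph{Arch. Rational Mech. Anal.} 126 (1994).

\bibitem{BN} M. D. Bustamante and S. Nazarenko, Derivation of the Biot--Savart equation from the nonlinear Schr\"odinger equation, \emph{Phys. Rev. E} 92 (2015); arXiv:1507.07806.

\bibitem{CJ} A. Contreras and R. L. Jerrard, Nearly parallel vortex filaments in the 3D Ginzburg--Landau equations, \emph{Geom. Funct. Anal.} 27 (2017); arXiv:1606.00732.

\bibitem{CM} M. Costabel and A. McIntosh, On Bogovski\u\i\ and regularized Poincar\'e integral operators for de Rham complexes on Lipschitz domains, \emph{Math. Z.} 265 (2010).

\bibitem{DJMW} M. del Pino, R. Juneman, M. Musso and J. Wei, On the vortex filament conjecture for the Gross--Pitaevskii equation, arXiv:2609.13078.

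\bibitem{GPS} P. Gravejat, E. Pacherie and D. Smets, On the stability of the Ginzburg--Landau vortex, \emph{Proc. London Math. Soc.} 125 (2022); arXiv:2106.02511.

\bibitem{J} R. L. Jerrard, Vortex filament dynamics for Gross--Pitaevsky type equations, \emph{Ann. Sc. Norm. Super. Pisa} (5) 1 (2002), 733--768.

\bibitem{JS} R. L. Jerrard and D. Smets, Dynamics of nearly parallel vortex filaments for the Gross--Pitaevskii equation, \emph{Calc. Var. Partial Differential Equations} 60 (2021); arXiv:2006.03827.

\bibitem{JS2} R. L. Jerrard and D. Smets, On the motion of a curve by its binormal curvature, \emph{J. Eur. Math. Soc.} 17 (2015).

\bibitem{JSp1} R. L. Jerrard and D. Spirn, Refined Jacobian estimates for Ginzburg--Landau functionals, \emph{Indiana Univ. Math. J.} 56 (2007).

\bibitem{JSp2} R. L. Jerrard and D. Spirn, Refined Jacobian estimates and Gross--Pitaevsky vortex dynamics, \emph{Arch. Ration. Mech. Anal.} 190 (2008).

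\bibitem{KMD} R. Klein, A. Majda and K. Damodaran, Simplified equations for the interaction of nearly parallel vortex filaments, \emph{J. Fluid Mech.} 288 (1995).

\bibitem{Mi} P. Mironescu, Les minimiseurs locaux pour l'\'equation de Ginzburg--Landau sont \`a sym\'etrie radiale, \emph{C. R. Acad. Sci. Paris} 323 (1996).

\bibitem{PR} F. Pacard and T. Rivi\`ere, \emph{Linear and Nonlinear Aspects of Vortices}, Birkh\"auser, 2000.

\bibitem{RG} P. H. Roberts and J. Grant, Motions in a Bose condensate I. The structure of the large circular vortex, \emph{J. Phys. A} 4 (1971).

\bibitem{Ro} L. Rosenhead, The spread of vorticity in the wake behind a cylinder, \emph{Proc. Roy. Soc. London A} 127 (1930).

\bibitem{Sa} E. Sandier, Lower bounds for the energy of unit vector fields and applications, \emph{J. Funct. Anal.} 152 (1998).

\bibitem{SS} E. Sandier and S. Serfaty, \emph{Vortices in the Magnetic Ginzburg--Landau Model}, Birkh\"auser, 2007.

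\bibitem{Sc} K. W. Schwarz, Three-dimensional vortex dynamics in superfluid $^4$He: line-line and line-boundary interactions, \emph{Phys. Rev. B} 31 (1985).

\bibitem{Se} S. Serfaty, Mean field limits of the Gross--Pitaevskii and parabolic Ginzburg--Landau equations, \emph{J. Amer. Math. Soc.} 30 (2017); arXiv:1507.03821.

\end{thebibliography}

\end{document}
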